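\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\bigO}{\mathcal{O}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{On the free energy of determinantal gases in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the determinantal point process on $\C^{d}$ associated with the polynomials of degree less than $n$ and a weight $e^{-nQ}$. For $d=1$ this is the random normal matrix model. For every $d$ and every smooth, strongly convex, confining potential $Q$, we obtain the large $n$ expansion of the free energy to all orders. No symmetry or analyticity is assumed. The expansion contains no fractional powers of $n$, and its logarithmic terms are explicit and independent of $Q$. This gives a higher-dimensional version of the predictions of Jancovici--Manificat--Pisani and Zabrodin--Wiegmann. The main step is to show that the partition function agrees, to all orders, with that of a rotation-invariant weight constructed from a family of holomorphic discs.
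\end{abstract}

\section{Introduction and statement of results}

Let $d\geq 1$ and $D(x):=x(x+1)\cdots(x+d-1)/d!$. The polynomials of degree less than $n$ on $\C^{d}$ form a space of dimension $N=D(n)$. The determinantal gas with weight $e^{-nQ+f}$ is the probability measure
\begin{align}\label{gas}
\frac{1}{N!\,Z_{n}}\Big|\det\big(z_{k}^{\alpha}\big)_{|\alpha|<n,\;1\leq k\leq N}\Big|^{2}\prod_{k=1}^{N}e^{-nQ(z_{k})+f(z_{k})}dA(z_{k}), \qquad z_{1},\ldots,z_{N}\in\C^{d},
\end{align}
where $\alpha$ is a multi-index, $Q$ and $f$ are real-valued, and $dA$ is Lebesgue measure divided by $\pi^{d}$. The partition function is the Gram determinant
\begin{align}\label{Zn}
Z_{n}=Z_{n}(Q,f)=\det\bigg(\int_{\C^{d}}z^{\alpha}\overline{z}^{\beta}e^{-nQ+f}dA\bigg)_{|\alpha|,|\beta|<n}.
\end{align}
For $d=1$, \eqref{gas} is the eigenvalue distribution of a random normal matrix, or equivalently a planar Coulomb gas at inverse temperature $2$. The general case was studied by Berman \cite{Berman}. As $n\to+\infty$, the points concentrate on a compact set called the droplet. This paper determines the structure of the large $n$ asymptotics of the free energy $\ln Z_{n}$.

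\medskip For $d=1$ the problem has a long history. Jancovici, Manificat and Pisani \cite{JMP} predicted that the free energy contains a term $-\frac{\chi}{12}\ln n$, where $\chi$ is the Euler characteristic of the droplet. Zabrodin and Wiegmann \cite{ZW} proposed an expansion whose constant term involves determinants of Laplacians. For rotation-invariant potentials, the expansion was proved by Byun, Kang and Seo \cite{BKS}, and Ameur, Charlier and Cronvall \cite{ACC} showed that spectral gaps produce additional oscillatory terms. Weights with singularities are treated in \cite{BYY,Noda}. Without symmetry, Hedenmalm and Wennman \cite{HW} obtained complete expansions of the planar orthogonal polynomials, and the free energy for general potentials is the subject of the recent preprint \cite{General}.

\medskip Much less is known for $d\geq 2$. The leading term of $\ln Z_{n}$ has order $n^{d+1}$ and was identified with a Monge--Amp\`ere energy by Berman and Boucksom \cite{BB}. Complete expansions are available for the analogous gas on a compact manifold with a positively curved line bundle, where they follow from the Bergman kernel expansion and are closely related to analytic torsion, see \cite{KMMW,Finski}. In that setting the gas fills the whole manifold. In $\C^{d}$ the droplet has a boundary, across which the Bergman kernel expansion fails. The density is expected to drop there in a layer of width $n^{-1/2}$; see \cite{RS,ZZ,Molag} for results under symmetry or other structural assumptions. It is therefore natural to ask whether $\ln Z_{n}$ has a complete expansion when $d\geq2$, whether the boundary contributes half-integer powers of $n$, and whether the logarithmic terms are universal. To our knowledge these questions were open outside exactly solvable cases. We answer them for convex potentials.

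\medskip We call a smooth function \textit{strongly convex} if its real Hessian is positive definite at every point. With $B_{2\ell}$ the Bernoulli numbers, define the polynomial
\begin{align}\label{def of L}
L_{d}(x):=-\frac{d}{2}D(x)-d\sum_{\ell\geq1}\frac{B_{2\ell}}{(2\ell)!}D^{(2\ell-1)}(x).
\end{align}
For example,
\begin{align*}
L_{1}(x)=-\frac{x}{2}-\frac{1}{12},\qquad L_{2}(x)=-\frac{x^{2}}{2}-\frac{2x}{3}-\frac{1}{12},\qquad L_{3}(x)=-\frac{x^{3}}{4}-\frac{7x^{2}}{8}-\frac{3x}{4}-\frac{19}{240}.
\end{align*}

\begin{theorem}\label{thm:main}
Let $d\geq1$. Let $Q\in C^{\infty}(\C^{d})$ be strongly convex, with $Q(z)\to+\infty$ as $|z|\to+\infty$, and let $f\in C^{\infty}(\C^{d})$ be real-valued and bounded. There are constants $C_{m}=C_{m}(Q,f)$, $m\geq0$, such that for every fixed $M\geq1$,
\begin{align}\label{main expansion}
\ln Z_{n}(Q,f)=L_{d}(n)\ln n+\sum_{m=0}^{M}C_{m}\,n^{d+1-m}+\bigO(n^{d-M}),\qquad\mbox{as } n\to+\infty.
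\end{align}
\end{theorem}

\begin{remark}
The number $L_{d}(0)$ is the $d$-dimensional counterpart of the coefficient $-\frac{1}{12}$ predicted in \cite{JMP} for a simply connected droplet. Since $L_{d}$ does not depend on $f$, Theorem \ref{thm:main} also shows that $\ln\mathbb{E}\big[e^{\sum_{k}f(z_{k})}\big]$, for the gas with weight $e^{-nQ}$, has a complete expansion in integer powers of $n$. The support of $f$ may meet the boundary of the droplet.
\end{remark}

\begin{remark}
Some hypothesis on $Q$ is necessary, as the oscillations found in \cite{ACC} show. We do not treat general non-convex potentials. The proof determines each $C_{m}$ by a finite recursion, but we do not give closed formulas for these constants. The new cases of Theorem \ref{thm:main} are those with $d\geq2$.
\end{remark}

We deduce Theorem \ref{thm:main} from a symmetrization result. A function $g$ on $\C^{d}$ is called \textit{circular} if $g(e^{i\theta}z)=g(z)$ for all $\theta\in\mathbb{R}$. By Lemma \ref{lemma:reduction} below, it is enough to consider weights such that
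\begin{align}\label{normalized}
Q(z)=Q_{\infty}(z):=a|z|^{2}+b\quad\mbox{and}\quad f(z)=0\qquad\mbox{for } z\notin\mathcal{B},
\end{align}
where $a>0$, $b\in\mathbb{R}$, and $\mathcal{B}$ is a closed ball centered at $0$. For $w\in\C^{d}$, let
\begin{align}\label{def of Qtilde}
\widetilde{Q}(w):=\min\bigg\{\int_{0}^{2\pi}Q(z(\theta))\frac{d\theta}{2\pi}\;:\;z(\theta)=we^{i\theta}+\sum_{k\geq0}u_{k}e^{-ik\theta},\;\; u_{k}\in\C^{d},\;\sum_{k\geq0}|u_{k}|^{2}<\infty\bigg\}.
\end{align}
We will see that there is a unique minimizing curve $z_{w}$. For a homogeneous polynomial $h$ of degree $j$, let
\begin{align}\label{def of Nj}
\mathcal{N}_{j}(h):=\min_{\deg p<j}\int_{\C^{d}}|h+p|^{2}e^{-nQ+f}dA
\end{align}
be the squared norm of the orthogonal polynomial with leading part $h$.

\begin{theorem}\label{thm:sym}
Let $Q$ and $f$ be as in Theorem \ref{thm:main} and satisfy \eqref{normalized}. Then $\widetilde{Q}$ is smooth, circular, strongly convex, and equal to $Q_{\infty}$ outside $\mathcal{B}$. There are smooth real circular functions $\widetilde{f}_{0},\widetilde{f}_{1},\ldots$, supported in $\mathcal{B}$, such that for every fixed $M\geq1$,
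\begin{align}\label{symmetrization}
\mathcal{N}_{j}(h)=\big(1+\bigO(n^{-M})\big)\int_{\C^{d}}|h|^{2}\exp\bigg(-n\widetilde{Q}+\sum_{k=0}^{M-1}\frac{\widetilde{f}_{k}}{n^{k}}\bigg)dA,\qquad\mbox{as } n\to+\infty,
\end{align}
uniformly for all $j\geq0$ and all homogeneous polynomials $h$ of degree $j$. The first of these functions is
\begin{align}\label{f0}
\widetilde{f}_{0}(w)=\int_{0}^{2\pi}\Big(f-\frac12\ln\det\partial\overline{\partial}Q\Big)(z_{w}(\theta))\frac{d\theta}{2\pi}+\frac12\ln\det\partial\overline{\partial}\widetilde{Q}(w),
\end{align}
where $\partial\overline{\partial}Q$ denotes the complex Hessian of $Q$.
\end{theorem}

\subsection*{Outline of the proof of Theorem \ref{thm:main}.}

We regard $\mathcal{N}_{j}$ as a Hermitian matrix in the basis of monomials of degree $j$, and begin with the exact formula
\begin{align}\label{exact formula}
\ln Z_{n}=\sum_{j=0}^{n-1}\ln\det\mathcal{N}_{j}.
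\end{align}
For a circular weight the minimum in \eqref{def of Nj} is attained at $p=0$. We can then use Laplace's method in the radial variable and the Euler--Maclaurin formula in $j$, as is done in \cite{BKS} for $d=1$. The remaining $d-1$ variables are handled by the Bergman kernel expansion.

\medskip To reduce the general case to the circular one, we place the rotated potentials $Q(\overline{\lambda}y)$ on the circle $|\lambda|=1$ and extend them to the unit disc. The potential at $\lambda=0$ is then circular. The extension is made in two steps.
\begin{itemize}
\item The minimizers in \eqref{def of Qtilde} give a smooth solution of the homogeneous complex Monge--Amp\`ere equation with these boundary values. This is where convexity is needed. The use of holomorphic discs for this equation goes back to Lempert \cite{Lempert}, Semmes \cite{Semmes} and Donaldson \cite{Donaldson}. For $d=1$, rotated boundary values were related to the Hele-Shaw flow by Ross and Witt Nystr\"om \cite{RWN}.
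\item The extended potentials define a family of Hilbert norms indexed by the disc. A lower or upper bound on the curvature of such a family compares the norm at the center with the norms on the boundary. This principle is used in \cite{CS,Berndtsson,BL}, and it is known from \cite{MZ} that the curvature is asymptotically a Toeplitz operator. We correct the weight, order by order, until the curvature is $\bigO(n^{-M})$. The comparison then holds in both directions and gives \eqref{symmetrization}.
\end{itemize}

\paragraph{Outline of the paper.} Section \ref{section:prelim} contains the proof of \eqref{exact formula}, the reduction to \eqref{normalized}, and three lemmas. Circular weights are treated in Section \ref{section:circular}. Theorem \ref{thm:sym} is proved in Section \ref{section:sym}, and Theorem \ref{thm:main} in Section \ref{section:proof}. The results on Bergman kernels that we use are stated in Appendix \ref{appendix}.

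\section{Preliminaries}\label{section:prelim}

The letters $c$ and $C$ stand for positive constants independent of $n$, whose values may differ from line to line.

\begin{lemma}\label{lemma:exact}
Formula \eqref{exact formula} holds for all $n\geq1$.
\end{lemma}
\begin{proof}
Replace each $z^{\alpha}$ in \eqref{Zn} by its component orthogonal to the polynomials of degree less than $|\alpha|$. This change of basis is triangular with unit diagonal. The new Gram matrix is block diagonal, with blocks $\mathcal{N}_{0},\ldots,\mathcal{N}_{n-1}$.
\end{proof}

\begin{lemma}\label{lemma:reduction}
Let $Q,f$ be as in Theorem \ref{thm:main}. There is a pair $Q^{\sharp},f^{\sharp}$ which satisfies the same hypotheses and \eqref{normalized}, and such that $\ln Z_{n}(Q,f)=\ln Z_{n}(Q^{\sharp},f^{\sharp})+\bigO(n^{d}e^{-n})$.
\end{lemma}
\begin{proof}
By convexity, $Q(z)\geq c_{0}|z|-c_{1}$ for some $c_{0},c_{1}>0$. If $\deg p<n$, the submean inequality and the maximum principle on complex lines give
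\begin{align*}
|p(z)|^{2}\leq\big(C(1+|z|)\big)^{2n}\int_{|y|\leq1}|p|^{2}e^{-nQ+f}dA.
\end{align*}
Hence we can fix $R>1$ such that, for all $n$ and all such $p$,
\begin{align}\label{tail}
\int_{|z|>R}|p|^{2}e^{-n(c_{0}|z|-c_{1})+\|f\|_{\infty}}dA\leq Ce^{-n}\int_{|y|\leq1}|p|^{2}e^{-nQ+f}dA.
\end{align}
Let $Q_{\infty}=a(|z|^{2}-(R+1)^{2})$. For large $a\geq c_{0}$ we have $Q_{\infty}<Q-1$ for $|z|\leq R$, and $Q_{\infty}>Q+1$ for $R+2\leq|z|\leq R+3$. Let $\mathfrak{m}(s,t)$ be a regularized maximum, that is, a smooth convex function with $\mathfrak{m}_{s},\mathfrak{m}_{t}\geq0$ and $\mathfrak{m}_{s}+\mathfrak{m}_{t}=1$, which is at least $\max(s,t)$ and equals it for $|s-t|\geq1$.

Put $Q^{\sharp}=\mathfrak{m}(Q,Q_{\infty})$ for $|z|\leq R+3$ and $Q^{\sharp}=Q_{\infty}$ elsewhere. This function is smooth and strongly convex, equals $Q$ for $|z|\leq R$, and is at least $c_{0}|z|-c_{1}$. Let $f^{\sharp}$ be the product of $f$ with a compactly supported cutoff equal to $1$ for $|z|\leq R$. By \eqref{tail}, the two Gram matrices agree as quadratic forms up to a factor $1+\bigO(e^{-n})$.
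\end{proof}

From now on $Q_{\infty}$ and $\mathcal{B}$ are fixed.

\subsection{Useful lemmas}

We say that a quantity has an \textit{expansion of order $k$} if there are coefficients $\beta_{m}$ such that, for every $M$, it equals $\sum_{m=0}^{M}\beta_{m}n^{k-m}+\bigO(n^{k-M-1})$ as $n\to+\infty$. If it depends on parameters in a compact set, we require the $\beta_{m}$ to be smooth in the parameters and the error terms to be uniform.

\begin{lemma}\label{lemma:Gaussian}
The quantity $\ln Z_{n}(Q_{\infty},0)-L_{d}(n)\ln n$ has an expansion of order $d+1$.
\end{lemma}
\begin{proof}
The monomials are orthogonal, with squared norms $\alpha!\,(an)^{-|\alpha|-d}e^{-nb}$. The constants $a$ and $b$ contribute a polynomial in $n$ of degree at most $d+1$ to $\ln Z_{n}$, so we may take $a=1$ and $b=0$. There are $D(n-i)$ multi-indices with $|\alpha|<n$ and $\alpha_{1}\geq i$. Thus
\begin{align*}
\ln Z_{n}(Q_{\infty},0)=d\sum_{i=1}^{n}D(n-i)\ln\frac{i}{n}-dD(n)\ln n=d\sum_{k=0}^{d}\frac{(-1)^{k}D^{(k)}(n)}{k!}\sum_{i=1}^{n}i^{k}\ln\frac{i}{n}-dD(n)\ln n.
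\end{align*}
By the Euler--Maclaurin formula, $\sum_{i\leq n}i^{k}\ln(i/n)+\zeta(-k)\ln n$ has an expansion of order $k+1$. Since $\zeta(0)=-\frac12$, $\zeta(-2\ell)=0$ and $\zeta(1-2\ell)=-\frac{B_{2\ell}}{2\ell}$ for $\ell\geq1$, the coefficient of $\ln n$ is $L_{d}(n)$.
\end{proof}

We write $\hbar=1/n$, denote the variable in $\C^{d}$ by $y$, and use subscripts for derivatives, as in $\Psi_{i\bar{j}}=\partial_{i}\overline{\partial}_{j}\Psi$. Repeated coordinate indices are summed. A family of smooth real functions $\Psi$ is called \textit{controlled} if its members equal $Q_{\infty}$ outside $\mathcal{B}$, the matrices $(\Psi_{i\bar{j}})$ are uniformly positive definite, and the derivatives of each order are uniformly bounded on $\mathcal{B}$. Given such a $\Psi$, define vector fields $\delta^{i}$ by
\begin{align*}
\overline{\partial}_{j}=\Psi_{i\bar{j}}\,\delta^{i},\qquad\mbox{and let}\qquad\Gamma^{k}_{ij}:=\delta^{k}\Psi_{ij}.
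\end{align*}
Let $\mathcal{H}$ be the space of entire functions in $L^{2}(e^{-n\Psi}dA)$. For fixed $n$, neither this set nor its topology depends on $\Psi$. Let $P$ be the orthogonal projection onto $\mathcal{H}$, and let $T(u)F=P(uF)$ be the Toeplitz operator with symbol $u$.

The next lemma is the standard composition formula for Toeplitz operators, see \cite[Chapter 7]{MM} and \cite{Karabegov}. We include a proof because we need uniformity in $\Psi$.

\begin{lemma}\label{lemma:Toeplitz}
Let $u,v$ be smooth and supported in $\mathcal{B}$. For every fixed $K\geq3$,
\begin{align*}
T(u)T(v)=\sum_{k=0}^{K-1}\hbar^{k}\,T\big(\mathcal{C}_{k}(u,v)\big)+\bigO(\hbar^{K})
\end{align*}
in operator norm, uniformly for $\Psi$ in a controlled family and $u,v$ in a bounded subset of $C^{\infty}$. The $\mathcal{C}_{k}$ are bidifferential operators, covariant under unitary changes of variables, whose coefficients are universal smooth functions of finitely many derivatives of $\Psi$. Moreover,
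\begin{align}\label{C012}
\mathcal{C}_{0}(u,v)=uv,\qquad\mathcal{C}_{1}(u,v)=-u_{i}\,\delta^{i}v,\qquad\mathcal{C}_{2}(u,v)=\tfrac12\big(u_{ij}-\Gamma^{k}_{ij}u_{k}\big)\delta^{i}\delta^{j}v.
\end{align}
\end{lemma}
\begin{proof}
Let $\xi_{i}=\Psi_{i}$. The forms $dy_{i},d\xi_{i}$ are a basis of the complexified cotangent space, and $\delta^{i}$ is the vector field dual to $d\xi_{i}$ in this basis. In particular the $\delta^{i}$ commute, and $[\partial_{i},\delta^{k}]=-\Gamma^{k}_{ij}\delta^{j}$. For $F\in\mathcal{H}$ define
\begin{align*}
V_{\alpha}F(y):=\sum_{\beta\leq\alpha}\binom{\alpha}{\beta}(-\xi)^{\alpha-\beta}(\hbar\partial)^{\beta}F(y)=(\hbar\partial_{x})^{\alpha}\Big[F(x)e^{-n\xi(y)\cdot(x-y)}\Big]\Big|_{x=y},
\end{align*}
where the dot is the bilinear product on $\C^{d}$. For $|x-y|\leq\sqrt{\hbar}$ we have $n\Psi(x)=n\Psi(y)+2n\,\re\xi(y)\cdot(x-y)+\bigO(1)$. Cauchy's estimates on this ball, integrated over $y$, give $\|V_{\alpha}F\|\leq C\hbar^{|\alpha|/2}\|F\|$. Let
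\begin{align*}
W_{v}F:=\sum_{|\alpha|\leq2K}\frac{\delta^{\alpha}v}{\alpha!}V_{\alpha}F.
\end{align*}
Since $\delta^{i}V_{\alpha}F=-\alpha_{i}V_{\alpha-e_{i}}F$, only terms with $|\alpha|=2K$ survive in $\delta^{i}W_{v}F$. Hence $\|\overline{\partial}W_{v}F\|\leq C\hbar^{K}\|F\|$, and H\"ormander's estimate \cite{Hormander} gives $(1-P)W_{v}=\bigO(\hbar^{K})$.

For a smooth compactly supported $g$, integration by parts gives $P(gV_{\alpha}F)=T(S_{\alpha}g)F$, where
\begin{align*}
S_{\alpha}g:=\sum_{\beta\leq\alpha}\binom{\alpha}{\beta}(\xi-\hbar\partial)^{\beta}\big[(-\xi)^{\alpha-\beta}g\big].
\end{align*}
Put $\sigma(u,v):=\sum_{|\alpha|\leq2K}S_{\alpha}(u\,\delta^{\alpha}v)/\alpha!$ and $\sigma v:=\sigma(1,v)$. Then $PW_{v}=T(\sigma v)$ and $PuW_{v}=T(\sigma(u,v))$, so
\begin{align}\label{composition}
T(u)T(\sigma v)=T(\sigma(u,v))+\bigO(\hbar^{K}).
\end{align}
The definition of $S_{\alpha}$ and Leibniz's rule give
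\begin{align}\label{Leibniz}
S_{\alpha+e_{i}}=-\hbar\partial_{i}S_{\alpha}-[S_{\alpha},\xi_{i}],\qquad S_{\alpha}(ug)=\sum_{\gamma\leq\alpha}\binom{\alpha}{\gamma}\big((-\hbar\partial)^{\gamma}u\big)S_{\alpha-\gamma}g.
\end{align}
Thus $S_{e_{i}}=-\hbar\partial_{i}$ and $S_{e_{i}+e_{j}}=\hbar\Psi_{ij}+\hbar^{2}\partial_{i}\partial_{j}$. By induction, $S_{\alpha}$ is a polynomial in $\hbar$ divisible by $\hbar^{\lceil|\alpha|/2\rceil}$. It follows that
\begin{align*}
\sigma=1+\hbar\sigma_{1}+\cdots,\qquad\sigma_{1}=-\partial_{i}\delta^{i}+\tfrac12\Psi_{ij}\delta^{i}\delta^{j},\qquad[\sigma_{1},\delta^{k}]=\tfrac12\Gamma^{k}_{ij}\delta^{i}\delta^{j}.
\end{align*}
Inverting $\sigma$ modulo $\hbar^{K}$ in \eqref{composition} proves the expansion, with coefficients independent of $K$. Finally, by \eqref{Leibniz}, modulo $\hbar^{3}$ we have
\begin{align*}
\sigma(u,\sigma^{-1}v)=uv-\hbar\,u_{i}\delta^{i}v+\hbar^{2}\big(\tfrac12u_{ij}\delta^{i}\delta^{j}v-u_{k}[\sigma_{1},\delta^{k}]v\big),
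\end{align*}
which gives \eqref{C012}.
\end{proof}

Let $\D$ be the open unit disc and $\T$ its boundary. The following maximum principle is a form of the curvature comparison used in \cite{CS,Berndtsson}.

\begin{lemma}\label{lemma:max}
Let $\varphi(\lambda,y)$ be smooth and real on $\overline{\D}\times\C^{d}$, and equal to $nQ_{\infty}(y)$ for $y\notin\mathcal{B}$. Let $\|\cdot\|_{\lambda}$ denote the norm of $L^{2}(e^{-\varphi(\lambda,\cdot)}dA)$ on $\mathcal{H}$, as well as the dual norm on $\mathcal{H}^{*}$. With Toeplitz operators taken for this weight, suppose that for all $\lambda\in\D$ the self-adjoint operator
\begin{align}\label{def of Theta}
\Theta(\lambda):=T(\varphi_{\lambda\bar{\lambda}})+T(\varphi_{\bar{\lambda}})T(\varphi_{\lambda})-T(|\varphi_{\lambda}|^{2})
\end{align}
has norm at most $\epsilon$. If $F$ is a continuous, nowhere vanishing map from $\overline{\D}$ to $\mathcal{H}$ or to $\mathcal{H}^{*}$, holomorphic in $\D$, then
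\begin{align*}
\|F(0)\|_{0}^{2}\leq e^{\epsilon}\max_{\lambda\in\T}\|F(\lambda)\|_{\lambda}^{2}.
\end{align*}
\end{lemma}
\begin{proof}
Fix $\lambda\in\D$. Relative to the inner product at $\lambda$, the inner product at $\lambda+\mu$ is represented by
\begin{align*}
T\big(e^{\varphi(\lambda,\cdot)-\varphi(\lambda+\mu,\cdot)}\big)=U(\mu)^{*}U(\mu)-|\mu|^{2}\Theta(\lambda)+\bigO(|\mu|^{3}),\qquad\mbox{as }\mu\to0,
\end{align*}
where $U(\mu)=1-\mu T(\varphi_{\lambda})+\frac{\mu^{2}}{2}T(\varphi_{\lambda}^{2}-\varphi_{\lambda\lambda})$. This is Taylor's formula, with $n$ fixed. For $\mathcal{H}$-valued $F$ it follows that
\begin{align*}
\ln\|F(\lambda+\mu)\|_{\lambda+\mu}^{2}\geq\ln\|U(\mu)F(\lambda+\mu)\|_{\lambda}^{2}-\epsilon|\mu|^{2}+\bigO(|\mu|^{3}),
\end{align*}
with equality at $\mu=0$. For $\mathcal{H}^{*}$-valued $F$ the same holds with $F\circ U^{-1}$ in place of $UF$. In both cases the first term on the right is subharmonic in $\mu$, since it involves a holomorphic map and a fixed Hilbert norm. Hence the smooth function $\ln\|F(\lambda)\|_{\lambda}^{2}+\epsilon|\lambda|^{2}$ is subharmonic in $\D$, and the claim follows.
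\end{proof}

\section{Large $n$ asymptotics for circular weights}\label{section:circular}

\begin{proposition}\label{prop:circular}
Let $g_{\epsilon}(y)$ be real and smooth in $(\epsilon,y)\in[0,\epsilon_{0}]\times\C^{d}$. Suppose that each $g_{\epsilon}$ is circular and supported in $\mathcal{B}$, and that $Q_{\infty}+g_{\epsilon}$ is strictly plurisubharmonic. Then $\ln Z_{n}(Q_{\infty}+g_{\epsilon},0)-\ln Z_{n}(Q_{\infty},0)$ has an expansion of order $d+1$, with parameter $\epsilon$.
\end{proposition}

Let $\Psi=Q_{\infty}+sg_{\epsilon}$ for $s\in[0,1]$. This is a controlled family, and all expansions in this section have $(s,\epsilon)$ among their parameters. Since $\Psi$ is circular, $\mathcal{H}$ is the orthogonal sum of the spaces of homogeneous polynomials. Let $\{h_{j,k}\}_{k}$ be an orthonormal basis in degree $j$, and for a bounded circular function $G$ put
\begin{align*}
a_{j}(G):=\sum_{k}\int_{\C^{d}}G\,|h_{j,k}|^{2}e^{-n\Psi}dA.
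\end{align*}

Write $y=e^{x/2}\omega$ with $x\in\mathbb{R}$ and $|\omega|=1$. We normalize the surface measure $d\omega$ so that $dA=e^{d\cdot x}\,dx\,d\omega$. Let $U(x,\omega)=\Psi(y)$ and $\tau=\partial_{x}U$. Since $\partial_{x}^{2}U=\Psi_{i\bar{k}}y_{i}\overline{y}_{k}>0$, the function $\tau$ increases from $0$ to $+\infty$ along each ray. Integrating first in $x$ gives
\begin{align}\label{aj}
a_{j}(G)=\int_{|\omega|=1}\frac{I_{j}[G](\omega)}{I_{j}[1](\omega)}\,\rho_{j}(\omega)\,d\omega,\qquad I_{j}[G](\omega):=\int_{\mathbb{R}}G(e^{x/2}\omega)\,e^{(j+d)x-nU(x,\omega)}dx.
\end{align}
Here $\rho_{j}=I_{j}[1]\sum_{k}|h_{j,k}|^{2}$ is the Bergman density of the homogeneous polynomials of degree $j$ for the weight $I_{j}[1]$ on the sphere. Its integral is $\binom{j+d-1}{d-1}$.

Choose $r>0$ such that $\tau\leq\frac12$ for $|y|\leq4r$, and then $t_{0}>0$ such that $\tau\geq3t_{0}$ for $|y|\geq r/2$, for all $s$ and $\epsilon$. Let $\chi:\C^{d}\to[0,1]$ be smooth and radial, equal to $1$ for $|y|\leq r$ and to $0$ for $|y|\geq2r$. Differentiating \eqref{Zn}, we obtain
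\begin{align}\label{split}
\frac{\partial}{\partial s}\ln Z_{n}(\Psi,0)=-n(\Sigma_{1}+\Sigma_{2}),\qquad\Sigma_{1}:=\sum_{j=0}^{n-1}a_{j}(\chi g_{\epsilon}),\quad\Sigma_{2}:=\sum_{j=0}^{n-1}a_{j}\big((1-\chi)g_{\epsilon}\big).
\end{align}
Proposition \ref{prop:circular} follows by integrating \eqref{split} over $s$ and using the next two lemmas.

\begin{lemma}
The sum $\Sigma_{1}$ has an expansion of order $d$.
\end{lemma}
\begin{proof}
For $j\geq n$ and $|y|\leq4r$, the $x$-derivative of the exponent in \eqref{aj} is at least $j/2$. Translating $x$ by $\ln4$ gives $I_{j}[\chi]\leq2^{-j}I_{j}[1]$. Hence the sum defining $\Sigma_{1}$ can be extended to all $j\geq0$ with an error $\bigO(e^{-cn})$. The extended sum is the integral of $\chi g_{\epsilon}$ against the Bergman density of $\mathcal{H}$, so Lemma \ref{lemma:Bergman} (ii) applies.
\end{proof}

\begin{lemma}
The sum $\Sigma_{2}$ has an expansion of order $d$.
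\end{lemma}
\begin{proof}
Let $G=(1-\chi)g_{\epsilon}$ and $t=j/n$. If $t\leq t_{0}$ and $n$ is large, the $x$-derivative of the exponent in \eqref{aj} is at most $-t_{0}n$ for $|y|\geq r/2$. Translating $x$ by $-\ln4$ shows that these values of $j$ contribute $\bigO(e^{-cn})$ to $\Sigma_{2}$.

Now let $t\in[t_{0},1]$. The function $U(x,\omega)-tx$ has a unique nondegenerate minimum in $x$, located where $\tau=t$. Denote its value by $u_{t}(\omega)$. By Laplace's method, $\sqrt{n}\,e^{nu_{t}}I_{j}[1]$ and $\sqrt{n}\,e^{nu_{t}}I_{j}[G]$ have expansions of order $0$, with additional parameters $(t,\omega)$. The leading coefficient of the first is positive. All coefficients of the second vanish for $t<3t_{0}$.

To expand $\rho_{j}$, note that
\begin{align*}
t\ln|y|^{2}+u_{t}(y/|y|)=\min_{\zeta\in\C}\big(\Psi(e^{\zeta/2}y)-t\,\re\zeta\big).
\end{align*}
Restrict $y$ to a complex affine hyperplane not containing $0$. The function being minimized is then strictly plurisubharmonic in $(\zeta,y)$ and independent of $\im\zeta$. The complex Hessian of the minimum is a Schur complement of the complex Hessian of this function, and is therefore positive definite. Thus $u_{t}/t$ satisfies the hypothesis of Lemma \ref{lemma:Bergman} (i).

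We apply that lemma with $\gamma$ equal to a truncation of the expansion of $\sqrt{n}\,e^{nu_{t}}I_{j}[1]$, treating $1/n$ as one more parameter. By \eqref{extremal}, multiplying a weight by $1+\bigO(n^{-K})$ multiplies its Bergman density by $1+\bigO(n^{-K})$. Since $j=tn$, we conclude that $\rho_{j}$ has an expansion of order $d-1$. Hence, by \eqref{aj}, for every $M$,
\begin{align*}
a_{j}(G)=\sum_{m=0}^{M}\alpha_{m}(j/n)\,n^{d-1-m}+\bigO(n^{d-M-2}),\qquad\mbox{uniformly for }0\leq j<n,
\end{align*}
where the $\alpha_{m}$ are smooth on $[0,1]$, vanish on $[0,3t_{0}]$, and depend smoothly on $(s,\epsilon)$. By the Euler--Maclaurin formula, each sum $\sum_{j<n}\alpha_{m}(j/n)$ has an expansion of order $1$.
\end{proof}

\section{Large $n$ asymptotics of $\mathcal{N}_{j}$}\label{section:sym}

In this section $Q$ and $f$ are as in Theorem \ref{thm:sym}. In particular, the real Hessian of $Q$ is bounded above and below by positive constants.

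\subsection{The minimizing discs}

For $\lambda\in\T$, let $Q^{\lambda}(y):=Q(\overline{\lambda}y)$. Let $H^{2}_{0}$ be the space of $\C^{d}$-valued functions in the Hardy space of $\D$ that vanish at $0$, and let $dm$ be normalized arc length on $\T$. With $\lambda=e^{-i\theta}$ and $y(\lambda)=\lambda z(\theta)$, the problem \eqref{def of Qtilde} consists in minimizing
\begin{align*}
\int_{\T}Q^{\lambda}(y(\lambda))\,dm(\lambda),\qquad y\in w+H^{2}_{0}.
\end{align*}
This functional is continuous and uniformly convex on $L^{2}$, so it has a unique minimizer $y_{w}$. The minimizer is characterized by
\begin{align}\label{EL}
\Pi\big[\nabla Q^{\lambda}(y_{w}(\lambda))\big]=0,
\end{align}
where $\Pi$ is the orthogonal projection onto $H^{2}_{0}$ and $\nabla Q^{\lambda}=2\overline{\partial}Q^{\lambda}$ is the real gradient. Equivalently,
\begin{align*}
\eta_{w}(\lambda):=(\partial Q^{\lambda})(y_{w}(\lambda))
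\end{align*}
extends holomorphically to $\D$. For $w\notin\mathcal{B}$ the constant function $w$ satisfies \eqref{EL}, so $y_{w}\equiv w$. By uniqueness,
\begin{align}\label{equivariance}
y_{e^{i\alpha}w}(e^{i\alpha}\lambda)=e^{i\alpha}y_{w}(\lambda),\qquad\alpha\in\mathbb{R}.
\end{align}

\begin{lemma}\label{lemma:smooth}
The functions $y_{w}(\lambda)$ and $\eta_{w}(\lambda)$ are smooth in $(\lambda,w)\in\overline{\D}\times\C^{d}$.
\end{lemma}
\begin{proof}
Subtract the equations \eqref{EL} for $w$ and $w'$, and test against $y_{w}-y_{w'}-(w-w')\in H^{2}_{0}$. The bounds on the Hessian give $\|y_{w}-y_{w'}\|_{2}\leq C|w-w'|$. Together with \eqref{equivariance}, this shows that the angular difference quotients of $y_{w}$ are bounded in $L^{2}$. Hence $y_{w}$ belongs to the Sobolev space $W^{1,2}(\T)$.

Let $\mathcal{E}=H^{2}_{0}\cap W^{1,2}$. The map $(w,v)\mapsto\Pi[\nabla Q^{\lambda}(w+v)]$ is smooth from $\C^{d}\times\mathcal{E}$ to $\mathcal{E}$. Its derivative in $v$ at the minimizer is $v\mapsto\Pi(Av)$, where $A(\lambda)$ is the real Hessian of $Q^{\lambda}$ at $y_{w}(\lambda)$. The matrix $A$ is uniformly positive definite and belongs to $W^{1,2}$. Let $v\in\mathcal{E}$ and $g=\Pi(Av)$, and denote angular derivatives by dots. Testing this equation against $v$, and its derivative against $\dot{v}$, gives
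\begin{align*}
c\|v\|_{2}\leq\|g\|_{2},\qquad c\|\dot{v}\|_{2}\leq\|\dot{g}\|_{2}+\|\dot{A}\|_{2}\|v\|_{\infty}.
\end{align*}
Since $\|v\|_{\infty}^{2}\leq C\|v\|_{2}\|\dot{v}\|_{2}$, we obtain $\|v\|_{\mathcal{E}}\leq C\|g\|_{\mathcal{E}}$. This estimate holds uniformly along the segment from the identity matrix to $A$, so the derivative is invertible by the method of continuity.

By the implicit function theorem and the uniqueness of solutions to \eqref{EL}, the map $w\mapsto y_{w}\in W^{1,2}$ is smooth. In particular $w\mapsto y_{w}(1)$ is smooth. By \eqref{equivariance}, $y_{w}(\lambda)=\lambda y_{\overline{\lambda}w}(1)$ for $\lambda\in\T$. Thus $y_{w}(\lambda)$ and $\eta_{w}(\lambda)$ are smooth on $\T\times\C^{d}$, and their holomorphic extensions are smooth on $\overline{\D}\times\C^{d}$.
\end{proof}

For $v\in\C^{d}$, let $Y_{v}(\lambda)$ and $E_{v}(\lambda)$ be the real directional derivatives of $y_{w}(\lambda)$ and $\eta_{w}(\lambda)$ with respect to $w$ in the direction $v$. They are holomorphic in $\lambda$, and $Y_{v}(0)=v$.

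\begin{lemma}\label{lemma:diffeo}
For each $w$, the function $\Omega(v,v'):=E_{v}\cdot Y_{v'}-E_{v'}\cdot Y_{v}$ is independent of $\lambda$, and
\begin{align}\label{positivity}
\re(E_{v}\cdot Y_{v})>0\qquad\mbox{for }\lambda\in\D\mbox{ and }v\neq0.
\end{align}
For each $\lambda\in\overline{\D}$, the map $w\mapsto y_{w}(\lambda)$ is a diffeomorphism of $\C^{d}$.
\end{lemma}
\begin{proof}
For $\lambda\in\T$, the quantity $2\,\re(E_{v}\cdot Y_{v'})$ is the real Hessian of $Q^{\lambda}$ evaluated on $(Y_{v},Y_{v'})$. By symmetry of the Hessian, the holomorphic function $\Omega(v,v')$ is purely imaginary on $\T$, and hence constant. For $v\neq0$, the harmonic function $\re(E_{v}\cdot Y_{v})$ is at least $c|Y_{v}|^{2}$ on $\T$, and $Y_{v}\not\equiv0$. This gives \eqref{positivity}, and so $Y_{v}$ does not vanish in $\D$.

If $Y_{v}$ vanished at a point of $\T$, then so would $E_{v}$, and hence $\Omega(v,iv)=0$. But evaluating at $\lambda=0$ gives
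\begin{align*}
\im\Omega(v,iv)=\re(E_{v}\cdot Y_{v})(0)+\re(E_{iv}\cdot Y_{iv})(0)>0.
\end{align*}
Thus $w\mapsto y_{w}(\lambda)$ is a local diffeomorphism for every $\lambda\in\overline{\D}$. It is the identity outside $\mathcal{B}$, so it is proper. It is therefore a covering map of $\C^{d}$, and hence a diffeomorphism.
\end{proof}

\subsection{The extended potential}

By Lemma \ref{lemma:diffeo}, the graphs of the functions $y_{w}$ form a smooth foliation of $\overline{\D}\times\C^{d}$. Define functions $X^{i}$ and an operator $\mathcal{L}$ on this set by
\begin{align*}
\big(X^{i}(\lambda,y_{w}(\lambda))\big)_{i=1}^{d}=y_{w}'(\lambda),\qquad(\mathcal{L}q)(\lambda,y_{w}(\lambda))=\partial_{\lambda}\partial_{\bar{\lambda}}\big[q(\lambda,y_{w}(\lambda))\big].
\end{align*}
Thus $\mathcal{L}q$ is the complex Hessian of $q$ in the variables $(\lambda,y)$, evaluated on the vector $(1,X)$. In the coordinates $(\lambda,w)$, the Dirichlet problem for $\mathcal{L}$ is the usual one on $\D$ with a parameter $w$. For smooth data it has a unique smooth solution. Let $\Phi$ be the solution of
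\begin{align*}
\mathcal{L}\Phi=0,\qquad\Phi(\lambda,y)=Q^{\lambda}(y)\quad\mbox{for }\lambda\in\T.
\end{align*}
Then $\Phi(0,\cdot)=\widetilde{Q}$, and $\Phi=Q_{\infty}$ for $y\notin\mathcal{B}$. By \eqref{equivariance}, $\Phi$ is invariant under
\begin{align}\label{rotation}
(\lambda,y)\mapsto(e^{i\alpha}\lambda,e^{i\alpha}y),\qquad\alpha\in\mathbb{R}.
\end{align}

For a real function $\Psi(\lambda,y)$ which is strictly plurisubharmonic in $y$, let
\begin{align*}
\mathfrak{c}(\Psi):=\Psi_{\lambda\bar{\lambda}}+\mathcal{C}_{1}(\Psi_{\bar{\lambda}},\Psi_{\lambda})=\Psi_{\lambda\bar{\lambda}}-\Psi_{i\bar{\lambda}}\,\delta^{i}\Psi_{\lambda}.
\end{align*}
In expressions of this kind, $\delta^{i}$ and $\mathcal{C}_{k}$ are those of the potential $\Psi(\lambda,\cdot)$. The number $\mathfrak{c}(\Psi)$ is the minimum of the complex Hessian of $\Psi$ over the vectors $(1,V)$, $V\in\C^{d}$. The minimum is attained only at $V^{i}=-\delta^{i}\Psi_{\lambda}$.

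\begin{lemma}\label{lemma:Phi}
Each $\Phi(\lambda,\cdot)$ is strongly convex. For every smooth real $q$ we have
\begin{align}\label{three identities}
\mathfrak{c}(\Phi)=0,\qquad\frac{d}{d\epsilon}\Big|_{\epsilon=0}\mathfrak{c}(\Phi+\epsilon q)=\mathcal{L}q,\qquad\mathcal{C}_{2}(\Phi_{\bar{\lambda}},\Phi_{\lambda})=\tfrac12\mathcal{L}\ln\det(\Phi_{i\bar{j}}).
\end{align}
\end{lemma}
\begin{proof}
The derivative of $\Phi(\lambda,y_{w}(\lambda))$ with respect to $w$ in the direction $v$ is harmonic in $\lambda$. On $\T$ it equals the harmonic function $2\,\re(\eta_{w}\cdot Y_{v})$, so the two agree on $\overline{\D}$. Since $v\mapsto Y_{v}(\lambda)$ is onto,
\begin{align}\label{gradient}
(\partial_{y}\Phi)(\lambda,y_{w}(\lambda))=\eta_{w}(\lambda),\qquad\lambda\in\overline{\D}.
\end{align}
The real Hessian of $\Phi(\lambda,\cdot)$ on $(Y_{v},Y_{v})$ is therefore $2\,\re(E_{v}\cdot Y_{v})$. Strong convexity follows from \eqref{positivity} for $\lambda\in\D$, and from that of $Q$ for $\lambda\in\T$.

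Applying $\partial_{\bar{\lambda}}$ to \eqref{gradient} gives $\Phi_{j\bar{\lambda}}=-\Phi_{j\bar{l}}\overline{X^{l}}$, that is, $X^{i}=-\delta^{i}\Phi_{\lambda}$. So the minimum defining $\mathfrak{c}(\Phi)$ is attained at $X$, and $\mathfrak{c}(\Phi)=\mathcal{L}\Phi=0$. Differentiating this nondegenerate minimum gives the second identity in \eqref{three identities}.

For the third identity, let $u=\Phi_{\bar{\lambda}}$. Then $u_{ij}-\Gamma^{k}_{ij}u_{k}=-\Phi_{j\bar{l}}\,\partial_{i}\overline{X^{l}}$ and $\delta^{i}\delta^{j}\Phi_{\lambda}=-\delta^{j}X^{i}$. By \eqref{C012},
\begin{align*}
\mathcal{C}_{2}(\Phi_{\bar{\lambda}},\Phi_{\lambda})=\tfrac12\kappa,\qquad\kappa:=(\partial_{i}\overline{X^{l}})(\overline{\partial}_{l}X^{i}).
\end{align*}
Let $J$ be the real Jacobian of $w\mapsto y_{w}(\lambda)$. By \eqref{gradient}, $\Omega$ is the pullback under this map of the form $\Phi_{i\bar{j}}\,d\overline{y}_{j}\wedge dy_{i}$. Lemma \ref{lemma:diffeo} then shows that $J\det(\Phi_{i\bar{j}})$ is constant along each leaf. By Liouville's formula, $\partial_{\lambda}\ln J=\partial_{i}X^{i}$ along a leaf. The antiholomorphic derivative along the leaves is $\partial_{\bar{\lambda}}+\overline{X^{l}}\,\overline{\partial}_{l}$, and it annihilates each $X^{i}$. Commuting it with $\partial_{i}$ gives $\mathcal{L}\ln J=-\kappa$. Hence $\mathcal{L}\ln\det(\Phi_{i\bar{j}})=\kappa$.
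\end{proof}

\begin{lemma}\label{lemma:flat}
There are smooth real functions $q_{1},q_{2},\ldots$ on $\overline{\D}\times\C^{d}$, invariant under \eqref{rotation} and vanishing for $y\notin\mathcal{B}$, with the following property. For fixed $M\geq1$, let
\begin{align*}
\varphi:=n\Psi,\qquad\Psi:=\Phi+\sum_{k=1}^{M}\hbar^{k}q_{k}.
\end{align*}
Then $\varphi(\lambda,y)=(nQ-f)(\overline{\lambda}y)$ for $\lambda\in\T$, and the operator \eqref{def of Theta} is $\bigO(n^{-M})$ as $n\to+\infty$, uniformly for $\lambda\in\D$.
\end{lemma}
\begin{proof}
For any fixed smooth real $q_{k}$ supported in $\overline{\D}\times\mathcal{B}$, the functions $\Psi(\lambda,\cdot)$ with $\lambda\in\overline{\D}$ and $\hbar$ small form a controlled family, by Lemma \ref{lemma:Phi}. Moreover $\Psi_{\lambda}$ vanishes for $y\notin\mathcal{B}$. Lemma \ref{lemma:Toeplitz} with $K=M+2$ gives
\begin{align*}
\Theta=nT(\mathcal{R})+\bigO(n^{-M}),\qquad\mathcal{R}:=\mathfrak{c}(\Psi)+\sum_{k=2}^{M+1}\hbar^{k-1}\,\re\mathcal{C}_{k}(\Psi_{\bar{\lambda}},\Psi_{\lambda}).
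\end{align*}
We could take real parts here because $\Theta$ is self-adjoint.

The function $\mathcal{R}$ is smooth in $(\hbar,\lambda,y)$ for small $\hbar$, and vanishes for $y\notin\mathcal{B}$. By \eqref{three identities}, it vanishes at $\hbar=0$, and for $1\leq k\leq M$ its $k$-th Taylor coefficient in $\hbar$ has the form $\mathcal{L}q_{k}+r_{k}$. The function $r_{k}$ depends only on $\Phi,q_{1},\ldots,q_{k-1}$, and not on $M$. We define the $q_{k}$ recursively by
\begin{align}\label{recursion}
\mathcal{L}q_{k}=-r_{k},\qquad q_{k}(\lambda,y)=\begin{cases}-f(\overline{\lambda}y),&k=1,\\0,&k\geq2,\end{cases}\quad\mbox{for }\lambda\in\T.
\end{align}
By induction, the data in \eqref{recursion} are smooth, real, invariant under \eqref{rotation}, and zero for $y\notin\mathcal{B}$. The solutions inherit these properties. With this choice $\mathcal{R}=\bigO(\hbar^{M+1})$ uniformly, and the claim follows from $\|T(\mathcal{R})\|\leq\|\mathcal{R}\|_{\infty}$.
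\end{proof}

\subsection{Proof of Theorem \ref{thm:sym}}

The properties of $\widetilde{Q}=\Phi(0,\cdot)$ have been established above. Put $\widetilde{f}_{k}:=-q_{k+1}(0,\cdot)$. These functions are circular and supported in $\mathcal{B}$. By \eqref{three identities}, $r_{1}=\frac12\mathcal{L}\ln\det(\Phi_{i\bar{j}})$. Hence $q_{1}+\frac12\ln\det(\Phi_{i\bar{j}})$ is harmonic on each leaf, and the mean value property gives \eqref{f0}.

Let $\varphi$ be as in Lemma \ref{lemma:flat}, so that Lemma \ref{lemma:max} applies with $\epsilon=\bigO(n^{-M})$. The norm $\|\cdot\|_{1}$ at $\lambda=1$ is that of the weight $e^{-nQ+f}$, and the integral in \eqref{symmetrization} is $\|h\|_{0}^{2}$. For $\lambda\in\T$ and $G\in\mathcal{H}$, a change of variables gives
\begin{align}\label{boundary norms}
\|G\|_{\lambda}=\|G(\lambda\,\cdot)\|_{1}.
\end{align}
Let $h\neq0$ be homogeneous of degree $j$. Let $p_{h}$ be the polynomial with leading part $h$ that is orthogonal, for the weight $e^{-nQ+f}$, to all polynomials of lower degree. Then $\mathcal{N}_{j}(h)=\|p_{h}\|_{1}^{2}$.

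The map $F(\lambda)(y)=\lambda^{j}p_{h}(y/\lambda)$ is polynomial in $\lambda$ and nowhere zero, and $F(0)=h$. By \eqref{boundary norms}, $\|F(\lambda)\|_{\lambda}=\|p_{h}\|_{1}$ on $\T$. Lemma \ref{lemma:max} gives
\begin{align}\label{first inequality}
\|h\|_{0}^{2}\leq e^{\epsilon}\mathcal{N}_{j}(h).
\end{align}

For the reverse inequality, let $\ell(G)=\langle G,p_{h}\rangle_{1}/\|p_{h}\|_{1}^{2}$. This functional vanishes on polynomials of degree less than $j$, and satisfies $\ell(h)=1$ and $\|\ell\|_{1}^{2}=1/\mathcal{N}_{j}(h)$. Writing $G_{k}$ for the homogeneous components of $G\in\mathcal{H}$, define
\begin{align*}
\ell_{\lambda}(G):=\lambda^{-j}\ell\big(G(\lambda\,\cdot)\big)=\sum_{k\geq j}\lambda^{k-j}\ell(G_{k}).
\end{align*}
For the equivalent norm defined by the weight $e^{-nQ_{\infty}}$, the functionals $G\mapsto\ell(G_{k})$ are mutually orthogonal, with square-summable norms. Hence $\lambda\mapsto\ell_{\lambda}\in\mathcal{H}^{*}$ is continuous on $\overline{\D}$ and holomorphic in $\D$. It is nowhere zero, because $\ell_{\lambda}(h)=1$. By \eqref{boundary norms}, $\|\ell_{\lambda}\|_{\lambda}=\|\ell\|_{1}$ on $\T$. A second application of Lemma \ref{lemma:max} gives
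\begin{align}\label{second inequality}
1=|\ell_{0}(h)|^{2}\leq\|\ell_{0}\|_{0}^{2}\,\|h\|_{0}^{2}\leq e^{\epsilon}\frac{\|h\|_{0}^{2}}{\mathcal{N}_{j}(h)}.
\end{align}
Since $\epsilon$ does not depend on $j$ or $h$, \eqref{first inequality} and \eqref{second inequality} prove \eqref{symmetrization}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{section:proof}

By Lemma \ref{lemma:reduction} we may assume \eqref{normalized}. Fix $M\geq1$ and let
\begin{align*}
g_{\epsilon}:=\widetilde{Q}-Q_{\infty}-\sum_{k=0}^{M-1}\epsilon^{k+1}\widetilde{f}_{k}.
\end{align*}
For $\epsilon$ in a small interval $[0,\epsilon_{0}]$, this family satisfies the hypotheses of Proposition \ref{prop:circular}. We apply \eqref{exact formula} to the weight $e^{-nQ+f}$ and to the circular weight $e^{-n(Q_{\infty}+g_{1/n})}$. By Theorem \ref{thm:sym}, the corresponding blocks agree as quadratic forms up to a factor $1+\bigO(n^{-M})$. Their sizes add up to $D(n)=\bigO(n^{d})$, so
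\begin{align*}
\ln Z_{n}(Q,f)&=\ln Z_{n}(Q_{\infty}+g_{1/n},0)+\bigO(n^{d-M})\\
&=\ln Z_{n}(Q_{\infty},0)+\sum_{m=0}^{M}\beta_{m}(1/n)\,n^{d+1-m}+\bigO(n^{d-M}),
\end{align*}
where the $\beta_{m}$ are the smooth functions given by Proposition \ref{prop:circular}. Expanding each $\beta_{m}$ at $0$ and using Lemma \ref{lemma:Gaussian}, we obtain \eqref{main expansion}. The constants $C_{m}$ do not depend on $M$, by uniqueness of asymptotic expansions. \qed

\appendix
\section{Asymptotics of Bergman densities}\label{appendix}

The Bergman density of a Hilbert space of holomorphic functions with weight $\varpi$ and orthonormal basis $\{h_{k}\}$ is
\begin{align}\label{extremal}
\varpi(y)\sum_{k}|h_{k}(y)|^{2}=\varpi(y)\sup_{\|F\|=1}|F(y)|^{2}.
\end{align}
We use the following two cases of the Bergman kernel expansion. Part (i) is the case of the line bundle $\mathcal{O}(1)$ on $\mathbb{CP}^{d-1}$, and is trivial for $d=1$.

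\begin{lemma}\label{lemma:Bergman}
(See \cite{Zelditch}, \cite{BBS} and \cite[Theorems 4.1.1 and 6.1.1]{MM}.)
\begin{itemize}
\item[(i)] Let $u$ and $\gamma>0$ be smooth real circular functions on the unit sphere of $\C^{d}$. Suppose that $\ln|y|^{2}+u(y/|y|)$ is strictly plurisubharmonic on every complex affine hyperplane not containing $0$. Then, for every $M$, the Bergman density of the homogeneous polynomials of degree $j$ in $L^{2}(e^{-ju}\gamma\,d\omega)$ equals $\sum_{m=0}^{M}b_{m}j^{d-1-m}+\bigO(j^{d-M-2})$ as $j\to+\infty$, uniformly on the sphere.
\item[(ii)] Let $\Psi$ be smooth and strictly plurisubharmonic on $\C^{d}$, and equal to $Q_{\infty}$ outside $\mathcal{B}$. Then, for every $M$, the Bergman density of the entire functions in $L^{2}(e^{-n\Psi}dA)$ equals $\sum_{m=0}^{M}b_{m}n^{d-m}+\bigO(n^{d-M-1})$ as $n\to+\infty$, uniformly on $\mathcal{B}$.
\end{itemize}
In both cases each $b_{m}$ is a smooth function of the point and of finitely many derivatives of the data at that point. The error terms are uniform when the data vary in a compact smooth family.
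\end{lemma}

\end{document}
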